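\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\HP}{HP}
\DeclareMathOperator{\Ch}{Ch}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\bT{\mathbb{T}}
\def\Gm{\mathbb{G}_m}
\def\O{\mathcal{O}}
\def\X{\mathcal{X}}
\def\G{\mathcal{G}}
\def\H{\mathcal{H}}
\def\I{\mathcal{I}}
\def\K{\mathcal{K}}
\def\M{\mathcal{M}}
\def\N{\mathcal{N}}
\def\fX{\mathfrak{X}}
\def\fZ{\mathfrak{Z}}
\def\g{\mathfrak{g}}
\def\h{\mathfrak{h}}
\def\m{\mathfrak{m}}
\def\per{\mathrm{per}}
\def\Om{\Omega^{(2)}}
\newcommand{\co}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
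\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conventions}[theorem]{Conventions}

\begin{document}
\title[Elliptic cohomology from derived double loop spaces]{Equivariant elliptic cohomology is secondary periodic cyclic homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The secondary Hochschild homology of To\"en and Vezzosi is the algebra of functions on the derived double loop space of a stack. We prove that this algebra, with its rotation action, computes complex analytic equivariant elliptic cohomology over the whole moduli stack of elliptic curves. The result applies to any reductive group acting on a smooth semiprojective variety, and to any torus acting on a smooth quasi-projective variety. No elliptic curve enters the construction: the curve is produced by the direction in which one takes periodic cyclic homology. It follows that the secondary Chern character of a sheaf of smooth and proper categories is a class in equivariant elliptic cohomology.
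\end{abstract}

\maketitle

Equivariant K-theory with complex coefficients can be extracted from a category. If a reductive group $G$ acts on a smooth projective variety $X$, then the Hochschild homology of the perfect complexes on the stack $\fX=X/G$ is the algebra of functions on the derived loop space $L\fX$. A theorem of Halpern-Leistner and Pomerleano \cite{HLPo} identifies the associated periodic cyclic homology with the equivariant topological K-theory of $X$. It has long been expected that elliptic cohomology arises in the same way, one categorical level higher (see \cite{BDR}). With this in mind, To\"en and Vezzosi \cite{TV09,TV15} defined a Chern character for sheaves of categories on $\fX$. It takes values in the rotation invariants of the \textit{secondary Hochschild homology}
\[
A(\fX):=R\Gamma(L^2\fX,\O),\qquad L^2\fX:=\Map(\bT^2,\fX),
\]
where $\bT^2=B\Z^2$ is the homotopy type of the torus.

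The difficulty with this proposal is that $\bT^2$ has no complex structure, whereas Grojnowski's equivariant elliptic cohomology \cite{Groj} depends on an elliptic curve. Sibilla and Tomasini conclude in the introduction to \cite{ST} that secondary Hochschild homology ``is insensitive to the complex moduli of elliptic curves, and therefore cannot be hoped to fully capture elliptic cohomology''. They replace $\bT^2$ by an algebraic elliptic curve, and recover Grojnowski's theory from the resulting mapping stack. The recent constructions of Bouaziz and Khan \cite{BK} and of Forero-Pulido and Tomasini \cite{FPT} also take a curve, or a family of curves, as their input.

In topology there is another source of complex moduli. Rezk \cite{Rezk} noticed that the two equivariant parameters $t=(t_1,t_2)$ of the rotation action may be read as a basis for a lattice in $\C$. Spong \cite{Spong} used this to construct Grojnowski's theory for tori from the Borel cohomology of topological double loop spaces. Our purpose is to show that Rezk's observation removes the difficulty in the proposal of To\"en and Vezzosi.

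Rotation gives two Connes operators $B_1,B_2$ on $A(\fX)$. We define the \textit{secondary periodic cyclic homology} in the direction $t$ by
\[
\HP^{(2)}_t(\fX):=H^*\big(A(\fX)((u)),\ \partial+u(t_1B_1+t_2B_2)\big).
\]
The mechanism is already visible for $\fX=B\Gm$. Here $A(\fX)=\C[z_1^{\pm1},z_2^{\pm1},\eta]$, where $z_1,z_2$ are the two holonomies and $\eta$ has degree $-1$, and
\[
t_1B_1+t_2B_2=\eta\Big(t_1z_2\frac{\partial}{\partial z_2}-t_2z_1\frac{\partial}{\partial z_1}\Big).
\]
On the locus $|z_1|=|z_2|=1$ this is, up to a scalar, the $\bar\partial$-operator of the elliptic curve $E_t=\C/(\Z t_1+\Z t_2)$.

We prove two statements in general. First, $\HP^{(2)}$ localises to a sheaf $\H(\fX)$ on the product of the space of lattices with the variety of commuting pairs in $G$. The restriction of this sheaf to unitary pairs is Grojnowski's sheaf, together with its ring structure and its $\C^\times\times \mathrm{SL}_2(\Z)$-action. Second, $\HP^{(2)}_t(\fX)$ itself, whose definition involves no holomorphic functions, is the global elliptic cohomology of $X$. That is, it is the hypercohomology of a complex whose cohomology sheaves are Grojnowski's sheaves $\G^*_{G,t}(X)$, so that there is a spectral sequence
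\[
H^p\big(E_{G,t},\G^q_{G,t}(X)\big)\Longrightarrow \HP^{(2)}_t(X/G).
\]
Both statements hold for every reductive group, connected or not, if $X$ is smooth and semiprojective. This covers smooth projective varieties, representations, cotangent bundles of flag varieties and smooth Nakajima quiver varieties. If $G$ is diagonalisable, they hold for every smooth $X$.

The main technical problem is that the Connes operators are differential operators on the variety of commuting pairs. For single loops they are linear over the invariant functions, and one can argue by completion, as H.~Chen does in \cite{Chen}. For double loops we treat the periodic complex as a complex of $D$-modules, and prove a vanishing theorem which makes it coherent. This allows us to pass from formal statements to both analytic and algebraic ones.

The paper is arranged as follows. Section~\ref{s:groj} describes Grojnowski's sheaf, and Section~\ref{s:def} defines $\H(\fX)$. Section~\ref{s:dmod} contains three lemmas on $D$-modules. In Section~\ref{s:formal} we compute the completion of $A(\fX)$ at a commuting pair and deduce the vanishing theorem. Section~\ref{s:gm} treats $B\Gm$, and Section~\ref{s:diag} treats diagonalisable groups. In Section~\ref{s:red} we pass to reductive groups. The main result is Theorem~\ref{main}, and the application to the secondary Chern character is Corollary~\ref{chern}.

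\begin{conventions}
We work over $\C$, with cohomological gradings. Varieties are quasi-projective, and neither varieties nor reductive groups need be connected. Mapping stacks and fibre products of stacks are derived. We write $H^*_G(X)$ for the Borel cohomology of the analytic space $X$ with complex coefficients, and $H_G$ for $H_G^*(\mathrm{pt})$.

A $G$-variety is \textit{proper over an affine} if it has a proper equivariant map to an affine $G$-variety $X_0$. It is \textit{semiprojective} if this map is also equivariant for actions of $\Gm$ which commute with $G$ and satisfy $\O(X_0)^{\Gm}=\C$.

Let $\X^+$ be the set of $(t_1,t_2)\in\C^2$ with $t_2\neq0$ and $\mathrm{Im}(t_1/t_2)>0$. A \textit{parameter space} is a complex manifold $V$ with a holomorphic map $t:V\to\X^+$. The main examples are $\X^+$ and a point. Put $k=\C[t_1^{\pm1},t_2]$, so that $\X^+\subset\Spec k$, and let $\C_t$ be the residue field at a closed point $t$.
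\end{conventions}

\section{Commuting pairs and Grojnowski's sheaf}\label{s:groj}

We begin by putting Grojnowski's construction in the form that we will use, in which a section is a family of germs indexed by commuting pairs. Other accounts are in \cite{Gan} and \cite{Spong}, and a similar use of commuting pairs is made in \cite{BET}.

\begin{notation}
For a reductive group $G$, let $\Ch(G):=\Hom(\Z^2,G)/\!\!/G$. Its closed points are the conjugacy classes of pairs $s=(s_1,s_2)$ of commuting semisimple elements. The centraliser $G_s$ is reductive, and if $X$ is a smooth $G$-variety then the fixed locus $X^s$ is smooth. Let $U_G\subset\Ch(G)$ be the set of pairs which lie in a compact subgroup.

Let $H$ be diagonalisable with Lie algebra $\h$, so that $\Ch(H)=H\times H$. Near a point $s$ we have the $\h$-valued function
\[
x_s\big(t,\ s\cdot\exp(2\pi i(\xi_1,\xi_2))\big):=t_1\xi_1+t_2\xi_2 .
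\]
For fixed $t\in\X^+$ these functions are charts on $U_H$, and we call the resulting complex manifold $E_{H,t}$. If $H$ is a torus of rank $r$, then $E_{H,t}\cong E_t^r$.
\end{notation}

\begin{definition}\label{grojdiag}
For a $\C$-algebra $K$, put $\widehat H_G(X;K):=\prod_j H^j_G(X)\otimes K$, graded by the parity of $j$. Let $H$ be diagonalisable, let $V$ be a parameter space, and let $v\in V$. Write
\[
K=\O_{V,v},\qquad O=\O_{V\times\h,(v,0)},\qquad \widehat O=\widehat H_H(\mathrm{pt};K).
\]
Thus $\widehat O$ is the completion of $O$ along $V\times\{0\}$, and is faithfully flat over $O$. For an $H$-variety $X$, a \textit{germ at $(v,s)$} is an element of
\[
H^*_H(X^s)\otimes_{H_H}O\ \subset\ \widehat H_H(X^s;K).
\]
A germ $\alpha$ at $(v,s)$ has a \textit{continuation} to every nearby point $(v',s')$, defined as follows. Let $Z$ be the kernel of the action of $H$ on $X^{s'}$. As $X$ has finitely many isotropy groups, for $s'$ near $s$ we have $X^{s'}\subset X^s$, $s\in Z\times Z$, and $x_s(t,s')\in\Lie Z$. Restrict $\alpha$ to $X^{s'}$ and write it as $\sum m_i\otimes f_i(w,x)$, where $m_i\in H^*_{H/Z}(X^{s'})$ and $(w,x)\in V\times\h$. The continuation is $\sum m_i\otimes f_i(w,x+x_s(t(w),s'))$.

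Let $\G^V_H(X)$ be the sheaf on $V\times\Ch(H)$ whose sections are the families of germs which are locally given by continuation.
\end{definition}

For a torus and a fixed $t$, continuation is Grojnowski's gluing map, so that the restriction of this sheaf to $E_{H,t}$ is Grojnowski's sheaf. To pass to reductive groups we need the components of $\Ch(G)$. The description below is familiar from \cite{BFM}.

\begin{lemma}\label{comp}
Let $s\in\Ch(G)$, let $T$ be a maximal torus of $G_s$, and let $H$ be the closed subgroup generated by $T$ and $s$. Let $Y=s\cdot(T\times T)$, let $N\subset G$ be the stabiliser of $Y$ under conjugation, and let $W=N/H$. Then $H$ is diagonalisable, $Y$ is a component of $\Ch(H)$, and $W$ is finite. The map $q:Y\to\Ch(G)$ is finite, its nonempty fibres are the $W$-orbits, and its image is a connected component. For each $s'\in Y$, the torus $T$ is maximal in $G_{s'}$, and $N\cap G_{s'}=N_{G_{s'}}(T)$.
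\end{lemma}

\begin{proof}
The group $H$ is diagonalisable, and its identity component is $T$ by maximality. It is generated by $T$ and $s'$ for any $s'\in Y$. Hence $Z_{G_{s'}}(T)=Z_G(H)=Z_{G_s}(T)$ has identity component $T$, and so $T$ is maximal in $G_{s'}$. The group $N$ normalises $H$, so its identity component centralises $H$ and equals $T$. The formula for $N\cap G_{s'}$ is immediate.

Suppose that $g$ conjugates a point of $Y$ to a point $s''$ of a set $Y'$ of the same kind. After changing $g$ by an element of $G_{s''}$, we may assume that it matches the maximal tori, and then $gYg^{-1}=Y'$. This describes the fibres of $q$, and shows that any two of the sets $q(Y)$ are equal or disjoint. The map $q$ is finite because its composite with $\Ch(G)\to\Ch(\mathrm{GL}_n)$ is finite for a faithful representation. There are countably many conjugacy classes of diagonalisable subgroups of $G$. Thus $\Ch(G)$ is a countable disjoint union of the irreducible closed sets $q(Y)$. Since $\C$ is uncountable, these are its connected components.
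\end{proof}

\begin{definition}\label{grojred}
Define $\G^V_G(X)$ on $V\times q(Y)$ to be $\big(q_*\,\G^V_H(X)|_{V\times Y}\big)^W$. For $V=\{t\}$, we denote its restriction to $U_G$ by $\G^*_{G,t}(X)$. This is a coherent sheaf on the compact analytic space $E_{G,t}:=(U_G,\G^*_{G,t}(\mathrm{pt}))$.
\end{definition}

If $G$ is connected, then on the component of the trivial pair this is Grojnowski's definition by Weyl invariants. If $G$ is finite, the stalk at $s$ is $H^*(X^s)^{G_s}$, as in Devoto's theory \cite{Dev}.

\section{The sheaf of secondary periodic cyclic homology}\label{s:def}

In this section we define periodic homology with coefficients in a $D$-module. Polynomial, holomorphic and formal functions will then be three choices of coefficients for the same object.

\begin{remark}\label{mixed}
A \textit{mixed complex} is a complex $(M,\partial)$ with square-zero operators $B_1,B_2$ of degree $-1$ which anticommute with $\partial$ and with each other. A \textit{mixed algebra} is a commutative dg algebra on which they act as derivations. In characteristic zero, complexes with a $\bT^2$-action are equivalent to mixed complexes up to quasi-isomorphism, compatibly with tensor products, and commutative algebras with a $\bT^2$-action are equivalent to mixed algebras. This is the two-variable form of the equivalence of \cite{TV11} and \cite{BN}, and it is natural in the lattice $\Z^2$. In particular, $A(\fX)$ is a mixed algebra.

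For a smooth affine variety $U$, the algebra $A(U)=\bT^2\otimes\O(U)$ is the free mixed algebra $\Om(U)$ on $\O(U)$. It has $\partial=0$, and in \'etale coordinates $y_j$ it is freely generated over $\O(U)$ by the elements $B_1y_j$, $B_2y_j$ and $B_1B_2y_j$.
\end{remark}

\begin{definition}
Let $M$ be a mixed complex of $k$-modules, and put $B_t=t_1B_1+t_2B_2$. With $u$ of degree $2$, define
\[
M^\per:=\big(M((u)),\partial+uB_t\big),\qquad \HP(M):=H^*(M^\per).
\]
We regard $\HP(M)$ as $\Z/2\Z$-graded. It depends only on the quasi-isomorphism class of $M$. Set $\HP^{(2)}_t(\fX):=\HP(A(\fX)\otimes\C_t)$.
\end{definition}

\begin{definition}\label{coeff}
Let $S$ be a finite disjoint union of products of copies of $\mathbb A^1$ and $\Gm$. Write $P=\O(S)$ and $R=\Om(S)$, let $D$ be the ring of differential operators on $S$, and let $D_k=D\otimes k$. Let $M$ be a mixed $R$-module. We always replace $M$ by a cofibrant model, so that tensor products over $P$ are derived. For a left $D_k$-module $\N$, make $M\co\N:=M\otimes_P\N$ into a mixed complex by
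\[
B_i(a\otimes n)=B_ia\otimes n+\sum_j(B_iz_j)a\otimes\frac{\partial n}{\partial z_j},
\]
where the $z_j$ are coordinates on $S$. Put $\HP(M;\N):=\HP(M\co\N)$. This has long exact sequences in both variables. It is a ring if $M$ is a mixed $R$-algebra and $\N$ is a ring of functions.

For a closed point $s\in S$ and a $k$-algebra $K$, the same formula defines operators on the derived completion
\[
\widehat M_{s,K}:=\varprojlim_n M\otimes_P(P/\m_s^n)\otimes K .
\]
\end{definition}

\begin{definition}
Let $\fX=X/G$. A morphism $\Ch(G)\to S$ gives a map $L^2\fX\to S$, and hence by adjunction a $\bT^2$-equivariant map $L^2\fX\to L^2S$. Thus $A(\fX)$ is a mixed $R$-algebra. Choose the morphism to be a closed embedding, taking $S=\Ch(G)$ when $G$ is diagonalisable. For a parameter space $V$, let $\H^V(\fX)$ be the sheaf associated to
\[
U\longmapsto\HP\big(A(\fX);\O(U)\big),
\]
where $U\subset V\times S$ is open in the analytic topology and $\O(U)$ is the ring of holomorphic functions. It is supported on $V\times\Ch(G)$.
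\end{definition}

\begin{remark}\label{finite}
In the cases that concern us, Proposition~\ref{conv} will show that the stalk of this sheaf at $(v,s)$ is $\HP(A(\fX);\O_{V\times S,(v,s)})$. Analytification commutes with direct image along finite maps. It follows, by comparing stalks, that a finite morphism $\Ch(G)\to S$ yields the direct image of $\H^V(\fX)$. In particular, the embedding does not matter.
\end{remark}

\section{Some properties of periodic complexes of $D$-modules}\label{s:dmod}

The algebra $A(\fX)$ usually has cohomology in infinitely many negative degrees, so its periodic complex involves infinite products. Here we give a condition under which these commute with change of coefficients, and a way of testing it on formal power series.

\begin{definition}
Let $M$ be a mixed $R$-module whose cohomology is bounded above. Then $\M:=M\co{D_k}$ is a mixed complex of right $D_k$-modules, with $H^j(\M)=H^j(M)\otimes_PD_k$. We call $M$ \textit{tame} if the complex $(H^\bullet(\M),B_t)$ is exact in all sufficiently negative degrees. We call $M$ \textit{convergent} if
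\[
\M^\per\otimes^L_{D_k}\N\longrightarrow M\co\N^\per
\]
is a quasi-isomorphism for every $\N$. Convergent modules are closed under cones and retracts, and for them $\HP(M;-)$ commutes with filtered colimits.
\end{definition}

\begin{lemma}\label{tame}
A tame module $M$ is convergent. If, moreover, each $H^j(M)$ is finitely generated over $P$, then each $H^j(\M^\per)$ is finitely generated over $D_k$.
\end{lemma}

\begin{proof}
The ring $D_k$ is noetherian of finite global dimension. It is therefore enough to treat free modules $\N$, that is, to show that $\HP$ commutes with direct sums of copies of $\M$. Take $j\ll0$ and consider the mixed subcomplex $\tau^{\le j}\M$. Its periodic complex is complete for the filtration by further truncations. The associated spectral sequence begins with $(H^{\le j}(\M),B_t)$, so that its next page is concentrated in degree $j$. Hence
\[
\HP(\tau^{\le j}\M)=\ker\big(B_t:H^j(\M)\to H^{j-1}(\M)\big),
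\]
and the same holds for any direct sum of copies of $\M$. The quotient $\M/\tau^{\le j}\M$ has bounded cohomology, so for it the spectral sequence is finite. Both assertions follow from the long exact sequence.
\end{proof}

The next lemma uses the countability argument of Dixmier's version of Schur's lemma.

\begin{lemma}\label{count}
Let $Q$ be a polynomial ring in $m$ variables, some of which may be inverted. Let $C$ be a complex of $Q$-modules whose cohomology has countable dimension over $\C$. If $H^j(C\otimes_Q^L\C_s)=0$ for all closed points $s$ and all $j_0-m\le j\le j_0$, then $H^{j_0}(C)=0$.
\end{lemma}

\begin{proof}
Let $z$ be one of the variables. By induction on $m$, for each $c\in\C$ the cone of $z-c$ on $C$ has no cohomology in degrees $j_0-1$ and $j_0$. Thus $H^{j_0}(C)$ is a vector space over $\C(z)$. This field has uncountable dimension over $\C$, so the vector space is zero.
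\end{proof}

\begin{lemma}\label{detect}
There is a constant $c$, depending only on $S$, with the following property. Let $C$ be a complex of right $D_k$-modules with finitely generated cohomology modules. Suppose that
\[
H^j\big(C\otimes^L_{D_k}(\widehat\O_{S,s}\otimes\C_t)\big)=0
\]
for $|j-j_0|\le c$ and for all closed points $s\in S$ and $t\in\Spec k$. Then $H^{j_0}(C)=0$.
\end{lemma}

\begin{proof}
Fix $t$, and put $C_t=C\otimes_k^L\C_t$ and $C_t^\vee=\RHom_D(C_t,D)$. Since $D$ is noetherian of finite global dimension, this duality has finite amplitude and is an involution on complexes with finitely generated cohomology modules. As a left $D$-module, $\widehat\O_{S,s}$ is the linear dual of $\C_s\otimes_PD$. Therefore
\[
C_t\otimes_D^L\widehat\O_{S,s}\simeq\RHom_D(C_t^\vee,\widehat\O_{S,s})\simeq\Hom_\C(\C_s\otimes^L_PC_t^\vee,\C).
\]
By Lemma~\ref{count} on each component of $S$, the cohomology of $C_t^\vee$ vanishes in an interval about $-j_0$. By duality, that of $C_t$ vanishes in an interval about $j_0$. Each step shortens the interval by an amount which depends only on $S$. Finally, apply Lemma~\ref{count} with $Q=k$.
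\end{proof}

\section{The double loop space near a commuting pair}\label{s:formal}

We now compute the completion of $A(\fX)$ at a point of $\Ch(G)$, and use the answer to show that $A(\fX)$ is tame. Proposition~\ref{formal} is the analogue for double loops of the localisation and completion theorems of \cite{Chen}. Throughout, $X$ is smooth, $\fX=X/G$ and $\fX_s=X^s/G_s$.

\begin{remark}\label{fg}
The stack $L^2\fX$ is the quotient by $G$ of a noetherian derived scheme with classical truncation
\[
\{(g_1,g_2,x)\in\Hom(\Z^2,G)\times X\mid g_1x=g_2x=x\}.
\]
In particular, the cohomology of $A(\fX)$ is bounded above. Suppose that $X$ is proper over the affine variety $X_0$, and let $Q$ be the coordinate ring of the corresponding scheme for $X_0$. By properness and reductivity, each $H^j(A(\fX))$ is a finite module over the finitely generated algebra $Q^G$. If $X$ is semiprojective, then $A(\fX)$ is graded by the weights of $\Gm$, and $Q^{G\times\Gm}$ is a quotient of $\O(\Ch(G))$. The weight zero part of $H^j(A(\fX))$ is then finite over $\O(\Ch(G))$.
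\end{remark}

\begin{definition}
For a $k$-algebra $K$, put
\[
\Om(\fX)_K:=\Tot R\Gamma(X\times G^\bullet,\Om\otimes K),
\]
where $X\times G^\bullet$ is the nerve of $X\to\fX$. This mixed algebra is the product of its homogeneous parts for the grading which counts the number of operators $B_i$.

Let $s\in\Ch(G)$, and let $Z$ be the closed subgroup generated by $s_1,s_2$. It is central in $G_s$ and acts trivially on $X^s$, so $BZ$ acts on $\fX_s$. The algebra $A(BZ)$ has no cohomology in positive degrees, so evaluation at $s$ is a map of mixed algebras $A(BZ)\to\C$. Define $\rho_s$ as the composite map of mixed algebras
\[
A(\fX)\to A(\fX_s)\to A(BZ)\otimes A(\fX_s)\to A(\fX_s)\to\Om(\fX_s)_K .
\]
The two middle arrows together give the pullback along translation by $s$ on $L^2\fX_s$. The ideal $\m_s$ acts on the target by raising the grading, so the target is complete, and $\rho_s$ extends to $\widehat{A(\fX)}_{s,K}$. This construction is natural in $(G,X,s)$ and in $K$.
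\end{definition}

\begin{proposition}\label{formal}
Suppose that $X$ is proper over an affine, or that $G$ is diagonalisable. If $K$ is noetherian, then $\rho_s:\widehat{A(\fX)}_{s,K}\to\Om(\fX_s)_K$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
If $G$ is diagonalisable, then by Sumihiro's theorem $X$ has a finite cover by invariant affine open sets, and this induces an open cover of $L^2\fX$. So we may assume that $X$ is proper over $X_0$. The claim concerns only the underlying complexes. We extend scalars to $K$ and omit it from the notation.

Let $I$ be the ideal pulled back from that of the closed orbit of $s$ in $\Hom(\Z^2,G)$, and let $\fZ\subset L^2\fX$ be the substack that it defines. The reduced stack underlying $\fZ$ is $X^s/G_s$. Let $\widehat\fZ$ be the formal completion of $L^2\fX$ along $\fZ$.

We first show that the completion of $A(\fX)$ at $\m_s$ is $R\Gamma(\widehat\fZ,\O)$. The cohomological dimension is finite, so by the Postnikov tower it suffices to compare the two completions for a coherent sheaf on the classical truncation. The theorem on formal functions reduces this to the case of a finite equivariant module $M$ over the ring $Q$ of Remark~\ref{fg}. We must show that the submodules $(I^nM)^G$ define the $\m_s$-adic topology on $M^G$. They define the $I^G$-adic topology, because $\bigoplus(I^nM)^G$ is a finite module over the finitely generated algebra $\bigoplus(I^n)^G$. Now a point $(g_1,g_2,x)$ with closed orbit has a reductive stabiliser, in which $g_1$ and $g_2$ are central, so $g_1$ and $g_2$ are semisimple. Hence $I$ vanishes on every closed orbit lying over $s$. It follows that $I^G$ and $\m_sQ^G$ have the same radical, as required.

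Next consider $L^2\fX_s\to L^2\fX$. Its relative tangent complex at $(s,x)$ is built from the cohomology of $\Z^2$ with coefficients in $\g/\g_s$ and $T_xX/T_xX^s$. These are sums of nontrivial characters, so the complex vanishes. The map is therefore \'etale along the locus with holonomy $s$, and it identifies the reduced stack of that locus with that of $\fZ$. Thus it induces an isomorphism of formal completions. After translating by $s$, we may assume that $s=1$.

Finally, $L^2$ preserves fibre products, so $L^2(X\times G^\bullet)$ is the nerve of $L^2X\to L^2\fX$. Write $L^2\fX=\widetilde Z/G$, with $\widetilde Z=L^2\fX\times_\fX X$. There is an equivariant closed immersion $L^2X\to\widetilde Z$ onto the locus $g_1=g_2=1$. The base change $G\times L^2X\to\widetilde Z$ of our map and this closed immersion factor through each other, so their nerves have the same totalisation. For a closed immersion of noetherian affine derived schemes, the totalisation of the functions on the nerve is the algebra of functions on the formal completion (\cite{Car}; see also the descent theorem for closed immersions in \cite{HLPr}). Applying this on smooth affine charts gives $R\Gamma(\widehat\fZ,\O)\simeq\Om(\fX)$.
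\end{proof}

The homotopy in the next proof is the usual one for a manifold with two de Rham differentials (compare \cite{KS}).

\begin{lemma}\label{euler}
\begin{enumerate}
\item The natural map $\Omega^\bullet\otimes K\to\Om\otimes K$ which sends $df$ to $B_tf$ induces an isomorphism of rings
\[
\widehat H_G(X;K)\cong\HP(\Om(\fX)_K).
\]
\item The ring $H^*=H^*(\Om(\fX)_K)$ has a derivation $\iota$ of degree $1$ such that $e=B_t\iota+\iota B_t$ is bijective on $H^j$ for $j<-\dim X$, and maps $H^0$ into its Jacobson radical.
\end{enumerate}
\end{lemma}

\begin{proof}
As $t_1$ is invertible, we may use $d=B_t$ and $d'=B_2$ in place of $B_1$ and $B_2$. Then $\Om(\fX)_K=\prod_{a,b\ge0}\Omega^{a,b}$, where $a$ counts the operators $d$ and $b$ counts the operators $d'$. Define a derivation by
\[
\iota(f)=\iota(df)=\iota(d'f)=0,\qquad\iota(dd'f)=d'f
\]
for functions $f$. It is natural for maps of smooth varieties, so it acts on $\Om(\fX)_K$. On $\Omega^{a,b}$ we have $e=b$. Thus $u^{-1}\iota/b$ contracts the periodic complex of the part with $b>0$.

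The remaining part is the product of the complexes $\Omega^{a,0}=R\Gamma(X\times G^\bullet,\Omega^a)[a]\otimes K$. These compute the cohomology of the exterior powers of the cotangent complex $[\Omega^1_X\to\g^*]$ of $\fX$ (see \cite{Tot}). They therefore have finite filtrations with quotients
\[
R\Gamma(X,\Omega^{p}\otimes\Sym^{a-p}\g^*)^G[p]\otimes K,
\]
and their cohomology lies in degrees between $-\dim X$ and $\dim X$. This gives (2), since an element of $H^0$ with no component in $\Omega^{0,0}$ lies in the radical. By the upper bound, we may allow arbitrary series in $u^{\pm1}$ in the periodic complex. The differential $ud$ preserves the difference between $a$ and the exponent of $u$. Grouping terms by this difference gives the product of all even shifts of the de Rham complex of $X\times G^\bullet$. Part (1) now follows from Grothendieck's comparison theorem.
\end{proof}

\begin{proposition}\label{conv}
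Let $\Ch(G)\to S$ be any morphism. If $X$ is proper over an affine, then $A(\fX)$ is tame. If $G$ is diagonalisable, then $A(\fX)$ is convergent for every smooth $X$.
\end{proposition}

\begin{proof}
The second statement follows from the first and Lemma~\ref{tame}, by a finite affine cover. For the first, write $H^j=H^j(A(\fX))$. By Remark~\ref{fg}, we may adjoin variables to $P$ to obtain a ring $P'=\O(S')$ which surjects onto $H^0$, and over which each $H^j$ is finite. We first prove tameness over $S'$.

By Lemma~\ref{detect}, it is enough to show that $(H^\bullet\otimes_{P'}\widehat\O_{S',y},B_t)$ is exact in degrees less than $-\dim X$, for all closed points $y$ and $t$. We may assume that $y\in\Spec H^0$. Let $s$ be its image in $\Ch(G)$. By Proposition~\ref{formal}, the $\m_s$-adic completion $\widehat H^j$ of $H^j$ is $H^j(\Om(\fX_s)_{\C_t})$, and our complex is the further completion of $\widehat H^\bullet$ at $\m_y$.

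The derivations $\iota$ and $e$ of Lemma~\ref{euler} extend to this completion by continuity. The derivation $e$ preserves $\m_y\widehat H^0$, since this ideal contains the radical. For $j<-\dim X$ it acts surjectively, and hence bijectively, on each of the finite dimensional spaces $\widehat H^j/\m_y^n\widehat H^j$. So it is bijective on their limit. Since $e$ is null-homotopic, the complex is exact in these degrees.

Let $D'$ be the ring of differential operators on $S'$. The complex $(H^\bullet\otimes_PD_k,B_t)$ is the derived tensor product of $(H^\bullet\otimes_{P'}D'_k,B_t)$ with the $P'$-flat module $P'\otimes_PD_k$. As $D'_k$ has finite global dimension, tameness over $S$ follows.
\end{proof}

\begin{definition}\label{germ}
Under the hypotheses of Proposition~\ref{formal}, let $(v,s)\in V\times\Ch(G)$ and $K=\O_{V,v}$. Taylor expansion along $S$, followed by $\rho_s$ and the isomorphism of Lemma~\ref{euler}, gives a ring homomorphism
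\[
\gamma_{v,s}:\H^V(\fX)_{v,s}\longrightarrow\widehat H_{G_s}(X^s;K).
\]
We call it the \textit{germ map}. It is natural in $(G,X,s)$ and in $V$. The same construction applies with $K$ replaced by the holomorphic functions on a neighbourhood of $v$. Thus, for a fixed section and a fixed $s$, each component of its image under $\gamma_{v,s}$ depends holomorphically on $v$.
\end{definition}

\section{A calculation for $B\Gm$}\label{s:gm}

We now justify the formula in the introduction and identify the germ map for a point.

\begin{lemma}\label{gm}
The mixed algebra $A(B\Gm)$ is equivalent to $\C[z_1^{\pm1},z_2^{\pm1},\eta]$, with $\eta$ of degree $-1$, $\partial=0$, and
\[
B_t=\eta\vartheta,\qquad\vartheta:=t_1z_2\frac{\partial}{\partial z_2}-t_2z_1\frac{\partial}{\partial z_1}.
\]
\end{lemma}

\begin{proof}
We have $L^2B\Gm=L(\Gm\times B\Gm)$. So the cohomology ring is as stated, with $z_1,z_2$ the holonomies, and by the Hochschild--Kostant--Rosenberg theorem we may take $\eta=-z_1^{-1}B_2z_1$. For $m,n\in\Z^2$, let $B_m=m_1B_1+m_2B_2$, and let $z^n$ be the holonomy along $n$. The class $z^{-n}B_mz^n$ is biadditive in $(m,n)$. It is primitive for the group structure of $L^2B\Gm$, so it lies in $\C\eta$. The resulting bilinear form is preserved up to scalars by $\mathrm{GL}_2(\Z)$, and so it is alternating. This proves the formula on cohomology.

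Take a model of $A(B\Gm)$ under $\Om(\Gm^2)$, and truncate it to a mixed algebra in degrees $-1$ and $0$. The elements $B_iz_j$ are cycles, and there are no boundaries in degree $-1$. The image of $\Om(\Gm^2)$ is therefore a quasi-isomorphic mixed subalgebra with $\partial=0$.
\end{proof}

\begin{lemma}\label{split}
Let $H=H'\times\Gm$ be diagonalisable, and let $X$ be a smooth $H$-variety on which $\Gm$ acts trivially. For each $D_k$-module $\N$ on $\Ch(H)$ there is a natural long exact sequence
\[
\cdots\to\HP(A(X/H);\N)\to\HP(A(X/H');\N)\xrightarrow{\ \vartheta\ }\HP(A(X/H');\N)\to\cdots.
\]
If $s=(s',s'')\in\Ch(H')\times\Gm^2$, then substitution of $x_{s''}$ for the coordinate on $\C$ gives an isomorphism of rings
\[
\H^{V\times\C}(X/H')_{(v,0),s'}\cong\H^V(X/H)_{v,s}.
\]
\end{lemma}

\begin{proof}
Let $A'=A(X/H')$. Since $A(X/H)=A'\otimes A(B\Gm)$, Lemma~\ref{gm} gives $A(X/H)\co\N=A'\co\N\oplus\eta A'\co\N$, with operator $B_t+\eta\vartheta$. This yields the sequence. The vector field $\vartheta$ vanishes nowhere and annihilates $x_{s''}$. It is therefore surjective on holomorphic germs at $(v,s)$, and its kernel consists of the germs of functions of $x_{s''}$ and of $V\times\Ch(H')$. The second statement follows.
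\end{proof}

\begin{lemma}\label{point}
Let $H$ be diagonalisable. Then $\H^V(BH)_{v,s}$ is the ring of germs $f(w,x_s)$ with $f\in O$. After a universal rescaling of the degrees in Lemma~\ref{euler}(1), the germ map sends $f(w,x_s)$ to $f\in\widehat O$.
\end{lemma}

\begin{proof}
The first statement follows from Lemma~\ref{split} by induction. The same calculation with formal coefficients shows that the periodic homology of the completion is the ring of power series in $x_s$ over $K$. It remains to find the image of $x_s$. By naturality and translation we may take $H=\Gm$ and $s=1$.

By Proposition~\ref{formal}, the ring $H^0(\Tot\Om(\Gm^\bullet))$ is $\C[[\log z_1,\log z_2]]$. Let $g$ be the coordinate on $\Gm$. The cocycle $g^{-1}B_mg$, in cosimplicial degree one, defines a primitive element of this ring, that is, a linear form in the $\log z_j$. Its dependence on $m$ is linear and $\mathrm{GL}_2(\Z)$-equivariant. By Schur's lemma it is $\kappa\log z^m$ for a constant $\kappa$. Hence the de Rham class of $g^{-1}dg$, which is a nonzero multiple of the first Chern class, corresponds to $\kappa(t_1\log z_1+t_2\log z_2)$. In particular $\kappa\ne0$, and $x_1$ corresponds to a nonzero constant multiple of $c_1$. We make this constant $1$ by multiplying the identification in degree $j$ by $c^j$, for a suitable $c\in\C^\times$, once and for all.
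\end{proof}

\section{The comparison for diagonalisable groups}\label{s:diag}

In this section $H$ is diagonalisable and $X$ is any smooth $H$-variety. We argue by induction on $\dim H$. Lemma~\ref{split} deals with the fixed loci of subtori, and the following lemma shows that what remains is concentrated at finitely many points.

\begin{notation}
Let $\I$ be the finite set of identity components of the infinite isotropy groups of $X$. For $J\subset\I$, put $X_J=\bigcap_{T\in J}X^T$, with $X_\emptyset=X$. Let $M$ be the total fibre of the cube $J\mapsto A(X_J/H)$. It is a convergent mixed module over $A(BH)$. Let $\Phi\subset U_H$ be the union of the sets $F\times F$, where $F$ runs over the finite isotropy groups.
\end{notation}

\begin{lemma}\label{cube}
\begin{enumerate}
\item Each $H^j(M)$ is annihilated by a power of the ideal of $\Phi$.
\item For every $s$, the kernel of $H^*_H(X^s)\to\bigoplus_{T\in\I}H^*_H(X^s\cap X^T)$ is finite dimensional. So is the cohomology of the total fibre of the cube formed by the de Rham complexes of the stacks $X_J^s/H$.
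\end{enumerate}
\end{lemma}

\begin{proof}
Let $s\notin\Phi$, and let $X'$ be an $H$-orbit of connected components of $X^s$. The generic isotropy group of $X'$ acts trivially on $X'$ and contains $s_1,s_2$, so it is infinite. Hence $X'\subset X^T$ for some $T\in\I$, and the cube $J\mapsto X'\cap X_J$ is constant in the direction $T$. By Proposition~\ref{formal}, the completion of $M$ at $s$ vanishes. If $X$ is affine, then $H^j(M)$ is a finite module over the finitely generated algebra $H^0(A(X/H))$, and (1) follows. The general case follows by a finite affine cover, keeping $\I$ and $\Phi$ fixed.

The modules in (2) are finitely generated over $H_H=\O(\h)$, so we need only show that they vanish on localising at $\xi\neq0$. By the localisation theorem \cite{AB}, we may replace $X^s$ by its fixed locus under the smallest subtorus whose Lie algebra contains $\xi$. As before, each $H$-orbit of components of this locus lies in some $X^T$. This makes the restriction map injective and the total fibre zero.
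\end{proof}

\begin{theorem}\label{stalk}
The germ map is an isomorphism of $\H^V(X/H)_{v,s}$ onto $H^*_H(X^s)\otimes_{H_H}O$.
\end{theorem}

\begin{proof}
We use induction on $\dim H$, for all $V$ at once. By Lemma~\ref{point}, the germ map is $O$-linear.

Suppose first that a nontrivial subtorus acts trivially. We can then write $H=H'\times\Gm$ as in Lemma~\ref{split}. Let $O'$ be the ring $O$ for $H'$. Lemma~\ref{split}, with the inductive hypothesis for $V$ and for $V\times\C$, shows that the product map
\[
\H^V(X/H')_{v,s'}\otimes_{O'}O\longrightarrow\H^V(X/H)_{v,s}
\]
is an isomorphism. Since $H^*_H(X^s)=H^*_{H'}(X^{s'})\otimes H_{\Gm}$, the theorem follows in this case. In particular, it holds for $X_J$ whenever $J\ne\emptyset$.

Now let $X$ be arbitrary. Consider the following property of a mixed $A(BH)$-module $M'$: the $O$-module $\HP(M';\O_{V\times S,(v,s)})$ is finitely generated, and its tensor product with $\widehat O$ maps isomorphically to $\HP(\widehat{M'}_{s,K})$. This property is preserved by cones, since $O$ is noetherian and $\widehat O$ is flat. It holds for $A(X_J/H)$ when $J\neq\emptyset$.

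It also holds for $M$. Indeed, by Lemma~\ref{cube}(1) the map $M\co{\O_{V\times S,(v,s)}}\to\widehat M_{s,K}$ is a quasi-isomorphism. By Lemmas~\ref{euler}(1) and \ref{cube}(2), the module $\HP(\widehat M_{s,K})$ is finite over $K$ and is annihilated by a power of the ideal of $0\in\h$.

The property therefore holds for $A(X/H)$. So the germ map embeds the stalk as a finitely generated $O$-submodule $L$ of $\widehat L:=\widehat H_H(X^s;K)$, and $L\otimes_O\widehat O=\widehat L$. It remains to identify $L$. Consider the restriction map
\[
r:\widehat L\longrightarrow\bigoplus_{T\in\I}\widehat H_H(X^s\cap X^T;K),
\]
and let $L_1$ be the submodule $\bigoplus_T H^*_H(X^s\cap X^T)\otimes_{H_H}O$ of its target. By the case already treated, $r(L)\subset L_1$. Faithful flatness gives
\[
r(\widehat L)\cap L_1=r(L),\qquad\ker r=\ker(r|_L)\otimes_O\widehat O .
\]
By Lemma~\ref{cube}(2), $\ker r$ is annihilated by a power of the ideal of $0\in\h$, and so $\ker r=\ker(r|_L)$. Hence $L=r^{-1}(L_1)$. The same argument applies with $H^*_H(X^s)\otimes_{H_H}O$ in place of $L$, so the two submodules are equal.
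\end{proof}

\begin{theorem}\label{glue}
The germ maps define an isomorphism of sheaves $\H^V(X/H)\cong\G^V_H(X)$.
\end{theorem}

\begin{proof}
Let $\alpha$ be a section near $(v,s)$. In view of Theorem~\ref{stalk}, we must show that $\gamma_{v',s'}(\alpha)$ is the continuation of $\gamma_{v,s}(\alpha)$ for all $(v',s')$ near $(v,s)$. There are finitely many possibilities for $X^{s'}$, so we may fix one of them, say $X'$. Both sides depend only on the restriction of $\alpha$ to $X'$, so we may assume that $X=X'$.

Let $Z$ be the kernel of the action. By Theorem~\ref{stalk}, near $(v,s)$ we can write $\alpha=\sum\mu_i\cdot f_i(w,x_s)$, where $f_i\in O$, and $\mu_i$ is pulled back from a section of $\H^V(X/(H/Z))$ whose germ at $(v,1)$ is a class $m_i\in H^*_{H/Z}(X)$. By the last sentence of Definition~\ref{germ}, this section also has germ $m_i$ at $(v',1)$. Since $s'$ maps to $1$ in $\Ch(H/Z)$, naturality gives $\gamma_{v',s'}(\mu_i)=m_i$. Finally $x_s=x_{s'}+x_s(t,s')$, so by Lemma~\ref{point} the germ of $f_i(w,x_s)$ at $(v',s')$ is the translate of $f_i$ in Definition~\ref{grojdiag}.
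\end{proof}

We turn to the algebraic statement. Fix $t\in\X^+$, and let $\O(U_H)$ be the ring of germs of holomorphic functions along the compact set $U_H\subset\Ch(H)$. The next proof is where the lattice condition on $t$ is needed.

\begin{theorem}\label{global}
The natural map $\HP^{(2)}_t(X/H)\to\HP(A(X/H);\O(U_H))$ is an isomorphism. The target is the hypercohomology of a $2$-periodic complex of sheaves $\K_H$ on $E_{H,t}$ with cohomology $\G^*_{H,t}(X)$.
\end{theorem}

\begin{proof}
The set $U_H$ has a basis of Stein neighbourhoods, so $R\Gamma(U_H,\O)=\O(U_H)$. Let $\M=A(X/H)\co{D_k}$, and define
\[
\K_H:=\M^\per\otimes^L_{D_k}\O_{\Ch(H)}|_{U_H},
\]
where $\O_{\Ch(H)}$ is the holomorphic structure sheaf and $k$ acts through $t$. By Proposition~\ref{conv} and Theorem~\ref{glue}, the cohomology of $\K_H$ is $\G^*_{H,t}(X)$. On a compact manifold $R\Gamma$ commutes with direct sums, so $R\Gamma(U_H,\K_H)=\M^\per\otimes^L_{D_k}\O(U_H)$. This proves the second statement.

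For the first we again use induction on $\dim H$. Suppose that $H=H'\times\Gm$ with $\Gm$ acting trivially. Expand an element of $\O(U_H)$ as a Laurent series in $z_1,z_2$. The operator $\vartheta$ multiplies the coefficient of $z_1^{n_1}z_2^{n_2}$ by $t_1n_2-t_2n_1$. Because $t_1,t_2$ span a lattice, these numbers are bounded away from zero for $n\neq0$. So $\vartheta$ is bijective on the series without constant term, and zero on the complementary summand $\O(U_{H'})$. The corresponding statement for Laurent polynomials is clear. By Lemma~\ref{split}, the map for $X/H$ is the map for $X/H'$ tensored with $\C\oplus\C\eta$, and so it is an isomorphism.

In general, this settles the case of $X_J$ for $J\ne\emptyset$, and we are left with $M$. For $s\in U_H$ we have $\C_s\otimes^L_P\O(U_H)=\C_s$, as one sees by applying $R\Gamma(U_H,-)$ to a Koszul resolution. Since $\Phi\subset U_H$, Lemma~\ref{cube}(1) shows that $M\to M\otimes_P\O(U_H)$ is a quasi-isomorphism.
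\end{proof}

\section{The comparison for reductive groups}\label{s:red}

It remains to show that secondary periodic cyclic homology obeys the formula by which Definition~\ref{grojred} extends Grojnowski's sheaf. Until Theorem~\ref{main}, let $X$ be a smooth semiprojective $G$-variety, and let $S$ be an affine space containing $\Ch(G)$. Split $A=A(X/G)$ as $A_0\oplus A_{\ne0}$ according to the weights of $\Gm$.

\begin{lemma}\label{weights}
The periodic homology of $A_{\ne0}\co\N$ vanishes for every $\N$, and so does that of every completion of $A_{\ne0}$.
\end{lemma}

\begin{proof}
The action of $\Gm$ gives a map of mixed $R$-modules $A\to\Om(\Gm)\otimes A$, which is split by evaluation at $1$. Thus $A_{\neq0}$ is a retract of $\Om(\Gm)_{\ne0}\otimes A$. Let $g$ be the coordinate on $\Gm$, and use the notation of Lemma~\ref{euler}. The derivation with
\[
g\mapsto0,\qquad d'g\mapsto0,\qquad dg\mapsto g,\qquad dd'g\mapsto d'g
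\]
has the weight as its anticommutator with $B_t$. Dividing it by the weight gives a $P$-linear operator $h$ on $\Om(\Gm)_{\ne0}\otimes A\otimes k$, which anticommutes with $\partial$ and satisfies $B_th+hB_t=1$. These relations persist after taking coefficients or completing, and $u^{-1}h$ contracts the periodic complex.
\end{proof}

Let $H$, $Y$, $W$ and $q$ be as in Lemma~\ref{comp}. Write $A(X/G)_Y$ and $A(X/H)_Y$ for the direct factors lying over $q(Y)$ and $Y$. The group $W$ acts on $X/H$ over $X/G$.

\begin{proposition}\label{abel}
For every $\N$, restriction gives an isomorphism
\[
\HP(A(X/G)_Y;\N)\cong\HP(A(X/H)_Y;\N)^W.
\]
\end{proposition}

\begin{proof}
Let $M$ be the weight zero part of the cone of $A(X/G)_Y\to A(X/H)_Y^W$. By Lemma~\ref{weights}, applied to $G$ and to $H$, we must show that $\HP(M;\N)=0$. The weight zero parts of the source and target are retracts of tame modules. Their cohomology modules are finite over $P$, by Remark~\ref{fg} and the finiteness of $q$. By Lemma~\ref{tame}, $M$ is convergent and $\M^\per$ has finitely generated cohomology modules. By Lemma~\ref{detect}, it therefore suffices to treat $\N=\widehat\O_{S,s}\otimes\C_t$, and we may take $s\in Y$.

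By finiteness, $M\co\N$ is now the completion of $M$ at $s$. Using Lemma~\ref{weights} again, together with Proposition~\ref{formal} and Lemma~\ref{euler}(1), we are reduced to the map
\[
\widehat H_{G_s}(X^s;\C)\longrightarrow\Big(\prod_{s'\in Ws}\widehat H_H(X^{s'};\C)\Big)^W=\widehat H_{N_{G_s}(T)}(X^s;\C).
\]
The equality here comes from Lemma~\ref{comp}. The map is an isomorphism because $T$ is a maximal torus of $G_s$, so that $G_s/N_{G_s}(T)$ has the rational cohomology of a point.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be a reductive group acting on a smooth variety $X$. Suppose that $X$ is semiprojective or that $G$ is diagonalisable.
\begin{enumerate}
\item For every parameter space $V$, the germ maps give an isomorphism
\[
\H^V(X/G)\cong\G^V_G(X)
\]
of sheaves of $\Z/2\Z$-graded rings, natural in $X$. For $V=\X^+$ it is equivariant under $\C^\times\times\mathrm{SL}_2(\Z)$. For $V=\{t\}$ it identifies the restriction of $\H^V(X/G)$ to $U_G$ with Grojnowski's sheaf $\G^*_{G,t}(X)$.
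\item For every $t\in\X^+$, there is a $2$-periodic complex of sheaves on $E_{G,t}$ with cohomology $\G^*_{G,t}(X)$ and hypercohomology $\HP^{(2)}_t(X/G)$. In particular, $\HP^{(2)}_t(X/G)$ is finite dimensional, and is the abutment of a spectral sequence with $E_2^{p,q}=H^p(E_{G,t},\G^q_{G,t}(X))$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apart from equivariance, the diagonalisable case is Theorems~\ref{glue} and \ref{global}. Let $X$ be semiprojective. By Proposition~\ref{abel} and Remark~\ref{finite}, the restriction of $\H^V(X/G)$ to $V\times q(Y)$ is $(q_*\H^V(X/H)|_{V\times Y})^W$. Theorem~\ref{glue} now gives the isomorphism in (1). For (2), take the complex $(q_*\K_H|_{Y\cap U_H})^W$ on each component. Its hypercohomology is identified by Theorem~\ref{global} and by Proposition~\ref{abel} with $\N=P\otimes\C_t$.

The group $\mathrm{SL}_2(\Z)$ acts by automorphisms of $\bT^2$, and hence on $t\in H_1(\bT^2;\C)$ and on $s\in\Hom(\Z^2,G)$. The sheaf $\H^V$ and the germ maps are defined in terms of $B_t$ alone, without a basis of $\Z^2$, so they are equivariant. Let $\lambda\in\C^\times$ act by $\lambda^j$ in degree $j$ of $A(X/G)$, and by the substitution $t\mapsto\lambda^2t$ on coefficients. This operator commutes with $\partial+uB_t$ up to the factor $\lambda$, so it acts on periodic homology. Under Lemma~\ref{euler}(1), a cochain of degree $b$ with values in $a$-forms becomes an element of degree $b-a$ which is homogeneous of degree $a$ in $t$. It is therefore multiplied by $\lambda^{a+b}$. So $\lambda$ acts on $H^j_{G_s}(X^s)$ by $\lambda^j$, which is the action on Grojnowski's sheaf used in \cite{Spong}.
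\end{proof}

Let $K_0^{(2)}(\fX)$ be the secondary K-theory of $\fX$, which receives the classes of sheaves of smooth and proper dg categories. The secondary Chern character of \cite{TV15} is a ring homomorphism $K_0^{(2)}(\fX)\to H^0(A(\fX)^{h\bT^2})$, by \cite[Theorem 6.20]{HSS}.

\begin{corollary}\label{chern}
Under the hypotheses of Theorem~\ref{main}, the secondary Chern character induces a ring homomorphism
\[
K_0^{(2)}(X/G)\longrightarrow\Gamma\big(\X^+\times U_G,\ \G^{\X^+}_G(X)\big)^{\mathrm{even}},
\]
natural in $X$. For each $t$, the restriction to $E_{G,t}$ lifts to the hypercohomology of Theorem~\ref{main}(2).
\end{corollary}

\begin{proof}
The homotopy fixed points are computed by $(A[[u_1,u_2]],\partial+u_1B_1+u_2B_2)$. The substitution $u_i=t_iu$ is a map of algebras from this complex to $(A\otimes k)^\per$. Extend the coefficients and apply Theorem~\ref{main}.
\end{proof}

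\begin{example}
For $\Gm$ acting on a point we obtain $\HP^{(2)}_t=\C\oplus\C\eta\cong H^*(E_t,\O)$. This has the shape of the splitting $\mathrm{TMF}^{S^1}\simeq\mathrm{TMF}\oplus\Sigma\mathrm{TMF}$ of \cite{GM}. If $\Gm$ acts on $\mathbb P^1$ with weight $n\geq 1$, then Grojnowski's sheaf is $\O\oplus\O(-E_t[n])$, where $E_t[n]$ is the divisor of $n$-torsion points. So $\HP^{(2)}_t(\mathbb P^1/\Gm)$ has even part of dimension $1$ and odd part of dimension $1+n^2$. The summand of dimension $n^2$ is dual to the space of theta functions $H^0(E_t,\O(E_t[n]))$.
\end{example}

\begin{remark}
Semiprojectivity was used only to obtain the finiteness in Proposition~\ref{abel}. We expect Theorem~\ref{main} to hold for all smooth $X$, but have not proved this for nonabelian $G$. We also make no claim that the map of Corollary~\ref{chern} is surjective.
\end{remark}

\end{document}
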